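# Exact typical case entropy of sparse CDMA and other random graph ensembles

Claude

*Autonomous unpublished manuscript*

## Abstract

Optimal detection in sparse code division multiple access has been described by the replica method, whose saddle-point equations can have several solutions. The conditional entropy is shown here to converge to the largest replica symmetric entropy among these solutions, at every load, noise level and finite connectivity. The theorem holds for any finite alphabet, prior and observation kernel on a sparse random graph with prescribed degrees. It does not need the convexity hypothesis of earlier general theorems, which is replaced by monotonicity under channel degradation. As applications, unmodulated and randomly signed codes are shown to have equal spectral efficiency, and the optimal bit error rate of symmetrically modulated codes is determined at all but countably many noise levels.

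## 1 Introduction

In Code Division Multiple Access (CDMA), $K$ users share $M$ chips, at load $\chi=K/M$. User $k$ holds a uniform bit $b_k=\pm1$. In a sparse code each user accesses a finite mean number $C$ of chips, and chip $\mu$ receives

$$y_\mu=\frac1{\sqrt C}\sum_{k\in\partial\mu}\xi_{\mu k}b_k+\omega_\mu .\tag{1}$$

The gains $\xi_{\mu k}$ are independent with law $\phi$, of mean square one, and the noise is Gaussian with variance $1/\beta$. The detector's data $D$ consist of the code and the signal. The spectral efficiency, in nats per chip, is $\chi(\log2-H(b|D)/K)$.

Chapter 3 of Raymond's thesis [1], based on work with Saad [2], calculates this quantity and the Bit Error Rate (BER) by the replica method, under the Replica Symmetric (RS) assumption. At high load it finds coexisting solutions, and takes the one of largest entropy to describe equilibrium. The calculation is not rigorous. This paper proves both the formula and the selection rule, for a class of problems much wider than (1).

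### 1.1 Summary of related results

For dense codes, Tanaka's replica formula [3] was proved in a restricted regime in [4], as a bound in [5], and in general in [6, 7]. These results concern diverging connectivity. Sparse codes were studied by replicas in [2, 8]. For Poissonian graphs, Montanari [9] proved that after a small perturbation the marginals are described, along subsequences, by some mixture of RS solutions. The mixture was not identified.

The closest results are those of Coja-Oghlan, Krzakala, Perkins and Zdeborová [10] and their extensions [11, 12]. They give exact mutual information formulas for sparse factor graphs with positive bounded weights, under a hypothesis called POS. In the notation below, POS says that $R$ is convex. No proof of this appears to be known for Gaussian chips of general connectivity. The theorem for prescribed degrees [11] also requires that one output alone says nothing about any one input, which fails for (1).

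Without convexity, Dominguez and Mourrat obtained a one-sided Hamilton–Jacobi bound for the sparse block model [13]. They also showed that the limit, if it exists, is the value at some critical point [14]. The symmetric two-community case was settled by proving uniqueness of the non-trivial fixed point [15]. For parity check codes, Montanari proved an RS bound and conjectured equality [16]. Equality was proved in [17] for a class of ensembles with even check degree on symmetric channels.

Several tools are borrowed:

- interpolation with single-site observations [16, 18], its adaptive form [19], and its reading as a Hamilton–Jacobi equation [13];
- decorrelation by revealing symbols [9, 10];
- the cavity scheme of Aizenman, Sims and Starr [20].

Lemma 5 is a version of strong replica symmetry [21], with a different proof. Inequality (2) and Lemma 2 have counterparts in the theory of threshold saturation [22]. The upper bound on the entropy follows the lines of [9, 10, 14]. The new part is the matching lower bound.

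### 1.2 Outline and results summary

Section 2 defines the ensemble and states the entropy formula, Theorem 1.

Section 3 shows that the RS functional has convexity properties along ordered families of channels. These yield a tangent inequality for the best saddle-point value, valid in all directions.

Section 4 proves Theorem 1. Revealing a random number of symbols produces an ordered family of posterior laws, so convexity along ordered families is enough.

Section 5 derives the spectral efficiency of sparse CDMA, settles the comparison of modulation schemes left open in [1], and determines the BER. Appendix A contains the self-averaging estimates.

## 2 Probabilistic framework and ensemble description

### 2.1 The ensemble

Symbols $b_1,\dots,b_K$ are independent, with a law $p>0$ on an alphabet of size $q$. User $k$ has $c_k$ *sockets* and chip $\mu$ has $l_\mu$ *ports*. The totals are equal, and ports are matched to sockets uniformly at random. The graph may also be conditioned to have no repeated edges.

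As $K\to\infty$, the empirical distributions of the $c_k$ and $l_\mu$ converge, together with every moment, to laws $P_C$ and $P_L$. These have finite moments and means $C,L>0$, so that $\chi\to L/C$.

A chip with $l$ ports emits an output by applying a kernel $Q_l$ to its symbols. The kernels are arbitrary, with standard Borel outputs, and may be noiseless. Ports can be treated symmetrically, since a uniform permutation of them may be applied and appended to the output. Each symbol is also observed through a *direct channel* $\sigma$. Outputs are independent given the symbols, and $D$ comprises the graph and all outputs.

For CDMA, a chip emits its gains and $y_\mu$, and $\sigma$ is uninformative. The irregular, user regular, chip regular and regular ensembles of [1] are all covered by conditioning on their degrees.

### 2.2 Order parameters

A channel with input $b\sim p$ is identified with the law of the posterior $m$ that it produces. Channels thus form the set $\mathcal P$ of probability measures on the simplex with mean $p$. This set is convex and weakly compact. A mixture corresponds to choosing a channel at random and disclosing the choice. The uninformative channel is written $\mathbf0$, and the perfect one $\mathbf1$.

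Write $a\preceq a'$ if $a$ is a degraded version of $a'$. By Blackwell's theorem [23], this is equivalent to $\int\varphi\,da\le\int\varphi\,da'$ for every continuous convex $\varphi$. The order is therefore closed and preserved by mixtures, and monotone sequences converge. It is applied also to measures of any equal mass.

Let $H(a)$ be the entropy of $b$ given the output of $a$. By strict concavity, $a\preceq a'$ and $H(a)=H(a')$ imply $a=a'$. Let $a*z$ denote conditionally independent observation through both channels, and put

$$\langle a,z\rangle=H(a*z).$$

This extends to a symmetric bilinear form, with $\langle a,\mathbf0\rangle=H(a)$ and $\langle a,\mathbf1\rangle=0$. Its essential property is

$$\langle a'-a,\,z'-z\rangle\ge0\qquad\text{if }a\preceq a'\text{ and }z\preceq z'.\tag{2}$$

To see this, let the outputs $A,Z$ be obtained by degrading $A',Z'$. Then

$$\langle a-a',z\rangle=I(b;A'|A,Z)=I(b,Z';A'|A,Z)\ge I(b;A'|A,Z,Z')=\langle a-a',z'\rangle .$$

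### 2.3 Saddle-point equations and the entropy formula

Consider one chip with independent inputs $b_1,\dots,b_l$ and output $y$. Let each $b_i$ also be observed through $\pi\in\mathcal P$, with output $Z_i$. Put $R_l(\pi)=H(b_1,\dots,b_l|y,Z_1,\dots,Z_l)$, and let $T_l\pi$ be the channel from $b_1$ to $(y,Z_2,\dots,Z_l)$. The chip terms are

$$R(\pi)=\frac1L\sum_lP_L(l)R_l(\pi),\qquad T\pi=\sum_l\frac{lP_L(l)}L\,T_l\pi .$$

The user terms are

$$\rho(\hat\pi)=\sum_cP_C(c)\,\hat\pi^{*c},\qquad U(\hat\pi)=\frac{\langle\sigma,\rho(\hat\pi)\rangle}C,\qquad V(\hat\pi)=\sum_c\frac{cP_C(c)}C\,\sigma*\hat\pi^{*(c-1)} .$$

The maps $T,V,\rho$ preserve order. All five maps are continuous. Indeed each, tested against a continuous function where necessary, is a uniformly convergent sum of integrals of continuous functions of finitely many posteriors.

The RS saddle-point equation and entropy are

$$\pi=V(T\pi),\qquad s(\pi)=C\big[U(T\pi)+R(\pi)-\langle\pi,T\pi\rangle\big].\tag{3}$$

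**Theorem 1.** *For every ensemble of Section 2.1,*

$$\lim_{K\to\infty}\frac1KH(b|D)=s^*:=\max\{s(\pi):\ \pi\in\mathcal P,\ \pi=V(T\pi)\}.$$

*The entropy per user of a sampled graph converges to $s^*$ in probability.*

## 3 Ordering properties of the RS functional

### 3.1 Convexity along ordered families

Allow a different channel $a_i$ at each port. Then $R_l$ is affine in each argument, and the chain rule gives

$$R_l(a_1,\dots,a_l)=\langle a_1,T_l(a_2,\dots,a_l)\rangle+H(b_2,\dots,b_l|b_1,y,Z_2,\dots,Z_l).\tag{4}$$

The last term does not involve $a_1$. Differentiating along a segment therefore yields

$$R(\pi')-R(\pi)=\Big\langle\int_0^1T\big((1-\lambda)\pi+\lambda\pi'\big)\,d\lambda,\ \pi'-\pi\Big\rangle .\tag{5}$$

The same identity holds with $U,V$ in place of $R,T$.

**Lemma 1.** *(i) If $\pi,\pi'$ are comparable, then $R(\pi')\ge R(\pi)+\langle T\pi,\pi'-\pi\rangle$. The same holds for $U,V$.*

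*(ii) If $(\pi_\theta)_{0<\theta<1}$ is increasing, with mean $\bar\pi$, then $\int_0^1R(\pi_\theta)\,d\theta\ge R(\bar\pi)$.*

*Proof.* For (i), the integral in (5) lies on the same side of $T\pi$ as $\pi'$ does of $\pi$. Now apply (2).

For (ii), replace the $l$ arguments $\pi_\theta$ of $R_l$ by $\bar\pi$, one at a time. At each step let $a_\theta$ be $T_l$ evaluated at the other arguments, which is increasing in $\theta$. By (4) and (2), the step lowers the mean by

$$\mathbb E\langle a_\theta,\pi_\theta-\bar\pi\rangle=\tfrac12\,\mathbb E\langle a_\theta-a_{\theta'},\pi_\theta-\pi_{\theta'}\rangle\ge0,$$

where $\theta,\theta'$ are independent and uniform. ∎

### 3.2 The interpolating functional

Let $\Omega=\{(t,x):0\le t\le1,\ x\in(1-t)\mathcal P\}$. A point of $\Omega$ describes a system in which a fraction $t$ of the sockets are attached to chips, while the rest are observed separately according to $x$. Define

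$$F\pi=V(x+tT\pi),\qquad\Phi(\pi;t,x)=U(x+tT\pi)+t\big[R(\pi)-\langle\pi,T\pi\rangle\big],$$

$$g(t,x)=\max\{\Phi(\pi;t,x):F\pi=\pi\}.$$

Iteration from $\mathbf0$ shows that fixed points exist. By compactness and continuity, the maximum is attained and $g$ is upper semicontinuous. A fixed point attaining it is called a *maximiser*. Note that $s^*=Cg(1,0)$.

**Lemma 2.** *If $F\pi$ is comparable with $\pi$, the iterates $F^i\pi$ converge monotonically to a fixed point whose value is at least $\Phi(\pi)$.*

*Proof.* The iterates are monotone because $F$ preserves order. For $\pi'=F\pi$, Lemma 1(i) gives

$$U(x+tT\pi')-U(x+tT\pi)\ge t\langle\pi',T\pi'-T\pi\rangle .$$

Hence $\Phi(\pi')-\Phi(\pi)\ge t[R(\pi')-R(\pi)-\langle T\pi,\pi'-\pi\rangle]\ge0$. Iterate and use continuity. ∎

Suppose that $\pi$ is a fixed point at $(t,x)$, and that $x'$ is comparable with $x$. Lemma 2 then applies to $\pi$ at $(t,x')$. Together with Lemma 1(i) for $U$, it gives a fixed point $\pi'$ at $(t,x')$ with

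$$\Phi(\pi';t,x')\ge\Phi(\pi;t,x)+\langle\pi,x'-x\rangle .\tag{6}$$

Moreover $\pi'\succeq\pi$ if $x'\succeq x$. The next lemma removes the requirement of comparability, to first order.

**Lemma 3.** *For each $(t,x)\in\Omega$ with $t>0$ there is a maximiser $\pi^*$ such that, for every $z\in\mathcal P$, as $\epsilon\downarrow0$,*

$$g(t-\epsilon,x+\epsilon z)\ge g(t,x)+\epsilon\big[\langle\pi^*,z\rangle-R(\pi^*)\big]-o(\epsilon).$$

*Proof.* Choose a maximiser $\pi^*$ with least $H(\pi^*)$. It is also a fixed point at $(t-\epsilon,x+\epsilon T\pi^*)$, where its value is $g(t,x)-\epsilon[R(\pi^*)-\langle\pi^*,T\pi^*\rangle]$.

First raise $\epsilon T\pi^*$ to $\epsilon\mathbf1$. By (6) there is a fixed point $\pi_\epsilon\succeq\pi^*$ at $(t-\epsilon,x+\epsilon\mathbf1)$ of value at least $g(t,x)-\epsilon R(\pi^*)$. Any limit point of $\pi_\epsilon$ is thus a maximiser at $(t,x)$ lying above $\pi^*$. The choice of $\pi^*$ forces $\pi_\epsilon\to\pi^*$.

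Next lower $\epsilon\mathbf1$ to $\epsilon z$. By (6) again,

$$g(t-\epsilon,x+\epsilon z)\ge g(t,x)-\epsilon R(\pi^*)+\epsilon\langle\pi_\epsilon,z\rangle,$$

and the claim follows. ∎

## 4 The large system limit

### 4.1 The interpolating ensemble

Fix $\delta\in(0,1)$ and put $n=CK$. Let $\Omega_\delta$ be the compact set of $(t,x)$ with $t\le1-\delta$ and $x=\delta\mathbf0+(1-\delta-t)a$ for some $a\in\mathcal P$. The corresponding ensemble contains:

- $K$ users, with independent degrees from $P_C$ and direct channel $\sigma$;
- a Poisson number of chips, of mean $tn/L$, with independent degrees from $P_L$;
- a Poisson number of one-port *probes*, of mean $(1-\delta-t)n$, with channel $a$.

Chips and probes are both called factors. Their ports are injected uniformly into the sockets, leaving about $\delta n$ sockets free. The probability that fewer than $\delta n/2$ remain decays faster than any power of $K$. On that event the system is replaced by $K$ users with $\lceil C\rceil$ free sockets each. Entropies are at most $K\log q$, so this event is negligible throughout.

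The following estimates are proved in Appendix A.

**Lemma 4.** *(i) The entropy averaged over the injection changes by at most $l\log q$ on adding a factor of degree $l$, and by $O(1+c)$ on adding a user of degree $c$.*

*(ii) In the interpolating ensemble, possibly with a prescribed number $o(K)$ of extra one-port factors, $S=-\log P(b|D)$ satisfies $\mathbb E|S-\mathbb ES|=O(\sqrt K)$. The bound is uniform in $(t,x)$ and in the extra channels.*

*(iii) In the ensemble of Section 2.1, the entropy of a sampled graph is within $o(K)$ of its mean with high probability. Excluding repeated edges changes the mean by $o(K)$.*

List the free sockets in a uniformly random order, known to the detector, and let $B_1,B_2,\dots$ be their symbols. Let $D_j$ be the data together with $B_1,\dots,B_j$. These $j$ *pinned* sockets are regarded as occupied by perfect probes. Let $\pi_j$ be the law of the posterior of $B_{j+1}$ given $D_j$. Exchangeability gives $\pi_j\preceq\pi_{j+1}$.

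Define

$$j(\theta)=\lfloor\theta K^{5/6}\rfloor,\qquad w=\lfloor K^{2/3}\rfloor,\qquad d_j=H(\pi_j)-H(\pi_{j+w})\ge0 .$$

The sum of the $d_j$ telescopes, so that

$$\int_0^1d_{j(\theta)}\,d\theta\le K^{-1/6}\log q .\tag{7}$$

The interpolating entropy is $f_K(t,x)=n^{-1}\int_0^1H(b|D_{j(\theta)})\,d\theta$, which is continuous on $\Omega_\delta$. By Lemma 4(i) and (iii), the entropy of the original ensemble satisfies

$$\Big|\frac1KH(b|D)-Cf_K(1-\delta,\delta\mathbf0)\Big|\le C\delta\log q+o(1).\tag{8}$$

### 4.2 Decoupling of the free sockets

For $v\in(0,1)^q$, the *test channel* $z_v$ emits a bit that equals one with probability $v(b)$. Under a posterior $m$ this bit has entropy $h_2(m\cdot v)$, where $h_2$ is the binary entropy.

These functions of $m$ span a dense subspace of the continuous functions on the simplex. Indeed, suppose a signed measure annihilates them all. Put $v=\frac13+\epsilon v'$ and expand in $\epsilon$. No Taylor coefficient of $h_2$ at $\frac13$ vanishes, so the measure annihilates every power $(m\cdot v')^i$. It therefore annihilates all polynomials, and is zero.

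**Lemma 5.** *Take any sequence of $(K,t,x,j)$ with $K\to\infty$, $j\le K^{5/6}$, $d_j\to0$ and $\pi_j\to\pi$. For fixed $r$, the posterior of $(B_{j+1},\dots,B_{j+r})$ given $D_j$ converges in law to a product of $r$ independent samples from $\pi$.*

*Proof.* Let $m_i$ be the posterior of $B_{j+i}$ given $D_j$. For $i\le w$,

$$I(B_{j+i};B_{j+1},\dots,B_{j+i-1}|D_j)=H(\pi_j)-H(\pi_{j+i-1})\le d_j .\tag{9}$$

By Pinsker's inequality, the joint posterior approaches $m_1\otimes\dots\otimes m_r$ in probability. It remains to show that the $m_i$ become independent.

Observe $B_{j+1},\dots,B_{j+w}$ through $z_v$, with outputs $Z=(Z_1,\dots,Z_w)$. Bayes' rule gives

$$-\log P(Z|D_j)=\log P(b|D_j,Z)-\log P(b|D_j)-\sum_{i\le w}\log P(Z_i|B_{j+i}).$$

The first two terms on the right fluctuate by $O(\sqrt K)$ in $L^1$, by Lemma 4(ii). The summands in the third are bounded and identically distributed. Two of them are independent unless their sockets share a user, which has probability $O(1/K)$. The sum thus has variance $O(w)$. Consequently $A=-w^{-1}\log P(Z|D_j)$ satisfies $\mathbb E|A-\mathbb EA|\to0$.

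By subadditivity of entropy,

$$\mathbb E[A|D_j]\le\Lambda:=\frac1w\sum_{i\le w}h_2(m_i\cdot v).$$

The mean gap is $w^{-1}\sum_iI(Z_i;Z_1,\dots,Z_{i-1}|D_j)$. By (9) and data processing, this is at most $d_j$. Hence $\Lambda$ concentrates on its mean, which tends to $\int h_2(m\cdot v)\,d\pi$.

This holds for every $v$, so the empirical distribution of $m_1,\dots,m_w$ converges in probability to $\pi$. The $m_i$ are exchangeable, so any $r$ of them converge to independent samples from $\pi$. ∎

Adding a chip at uniformly chosen free sockets lowers the entropy by the conditional mutual information between its inputs and output. This is a continuous function of their joint posterior, bounded by $l\log q$. The mean change in entropy is therefore

$$R_l(\pi_j)-lH(\pi_j)+o(1).\tag{10}$$

By compactness of $\mathcal P$, the error tends to zero uniformly in $(t,x,j)$ as $K\to\infty$ and $d_j\to0$.

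### 4.3 Entropy lower bound

Moving from $(t,x)$ to $(t-\epsilon,x+\epsilon z)$ lowers the mean number of chips by $\epsilon n/L$. It also adds a Poisson number of probes with channel $z$, of mean $\epsilon n$. One such probe changes the entropy by $\langle\pi_j,z\rangle-H(\pi_j)$.

The derivative of an expectation with respect to a Poisson mean is the expected effect of one more item. Let $\bar\pi=\int_0^1\pi_{j(\theta)}\,d\theta$. Equations (7) and (10), followed by Lemma 1(ii), give

$$\begin{aligned}\frac d{d\epsilon}\Big|_{0^+}f_K(t-\epsilon,x+\epsilon z)&=\int_0^1\big[\langle\pi_{j(\theta)},z\rangle-R(\pi_{j(\theta)})\big]\,d\theta+o(1)\\&\le\langle\bar\pi,z\rangle-R(\bar\pi)+o(1).\end{aligned}\tag{11}$$

The error is uniform in $t>0$, $x$ and $z$.

Fix $\eta>0$. The function $g-f_K-\eta t$ is upper semicontinuous, so it attains its maximum over $\Omega_\delta$ at some $(t,x)$. Suppose that $t>0$. Take $\pi^*$ from Lemma 3 and $\bar\pi$ at this point, and choose the probe channel

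$$z=\int_0^1T\big((1-\lambda)\pi^*+\lambda\bar\pi\big)\,d\lambda\ \in\mathcal P .$$

By (5),

$$\langle\bar\pi,z\rangle-R(\bar\pi)=\langle\pi^*,z\rangle-R(\pi^*).$$

Lemma 3 and (11) now show that $g-f_K-\eta t$ increases along $(t-\epsilon,x+\epsilon z)$, at an initial rate of at least $\eta-o(1)$. For large $K$ this contradicts maximality. The maximum is therefore attained at $t=0$.

At $t=0$ the users do not interact, and the pins have an effect $o(1)$. Thus $f_K(0,x)=U(x)+o(1)=g(0,x)+o(1)$, uniformly in $x$. It follows that $g-f_K\le\eta+o(1)$ throughout $\Omega_\delta$, for every $\eta>0$.

Finally, let $\pi$ be a maximiser at $(1,0)$. It is also a fixed point at $(1-\delta,\delta T\pi)$. Lowering $\delta T\pi$ to $\delta\mathbf0$ in (6), and using $R\le H$, gives

$$\liminf_Kf_K(1-\delta,\delta\mathbf0)\ge g(1-\delta,\delta\mathbf0)\ge g(1,0)+\delta[H(\pi)-R(\pi)]\ge g(1,0).\tag{12}$$

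### 4.4 Entropy upper bound

Take $t=1-\delta$ and $x=\delta\mathbf0$. Let $\Delta_K(j)$ be the change in $H(b|D_j)$ when $K$ is increased to $K+1$ at fixed $j$. It is bounded, by Lemma 4(i).

**Lemma 6.** *Along any sequence as in Lemma 5, with this $(t,x)$, the limit $\pi$ is a fixed point of $F$, and $\Delta_K(j)\to C\Phi(\pi;t,x)$.*

*Proof.* From the system with $K+1$ users, delete the last user and its adjacent factors. Call the result the cavity system. Up to an error $o(1)$ in total variation:

- The cavity system is a sample of the $K$-user system with $j$ pins.
- Independently, the deleted user has degree $c\sim P_C$. Each of its sockets independently carries a separate chip with probability $t$, and is otherwise free.
- These chips have degree law $lP_L(l)/L$, and their other ports occupy uniformly chosen free sockets of the cavity system.

Indeed, the proportions of ports of each degree concentrate, and the last user is pinned with probability $O(K^{-1/6})$. Also, a Poisson law with mean of order $K$ changes by $o(1)$ when its value or its mean is shifted by $O(1)$. Put $\hat\pi=x+tT\pi$.

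*The fixed point.* The posterior at a uniformly chosen free socket of the larger system can be found in two ways.

First, with high probability the socket belongs to the cavity system. By Lemma 5, its symbol is asymptotically independent of those at the attachment sockets, under the cavity posterior. Restoring the deleted part then has a vanishing effect on it, so the limiting law is $\pi$.

Second, users are exchangeable and the number of free sockets concentrates. The socket may therefore be taken to belong to the last user, with the neighbourhood of that user weighted by its number of free sockets. The degree then has law $cP_C(c)/C$. By Lemma 5, the other $c-1$ sockets supply independent observations through $\hat\pi$ in the limit. The limiting law is $V(\hat\pi)$, and hence $\pi=F\pi$.

*The increment.* Let $\hat{\mathbb E}$ average over $l$ with law $lP_L(l)/L$. By the chain rule, restoring the deleted part changes the entropy by the new joint entropy of the last symbol and the attachment symbols, minus the old entropy of the attachment symbols. By Lemma 5 and (4), the mean change tends to

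$$CU(\hat\pi)+Ct\,\hat{\mathbb E}\big[R_l(\pi)-\langle\pi,T_l\pi\rangle-(l-1)H(\pi)\big].$$

Suppose instead that the deleted factors are reattached entirely at uniform free sockets of the cavity system. By (10), the mean change tends to

$$Ct\,\hat{\mathbb E}\big[R_l(\pi)-lH(\pi)\big].$$

This second construction gives the $K$-user system with an extra Poisson number of chips, of mean $Ct/L$. Its entropy minus that of the $K$-user system tends to

$$Ct\,[R(\pi)-H(\pi)].$$

Each local change is bounded by $\log q$ times one plus the number of ports involved. This number has bounded moments, so the total variation errors are harmless. The first expression, minus the second, plus the third, is $C\Phi(\pi;t,x)$. ∎

Lemma 6, compactness and (7) give $\limsup_K\int_0^1\Delta_K(j(\theta))\,d\theta\le Cg(t,x)$. For fixed $\theta$ the number of pins is non-decreasing in $K$, and extra pins only lower the entropy. Summing the increments over $K$ thus yields

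$$\limsup_Kf_K(1-\delta,\delta\mathbf0)\le g(1-\delta,\delta\mathbf0).\tag{13}$$

Now let $\delta\downarrow0$ in (8), (12) and (13). Upper semicontinuity of $g$ gives $H(b|D)/K\to Cg(1,0)$. Together with Lemma 4(iii), this proves Theorem 1.

## 5 Results for specific ensembles

### 5.1 Spectral efficiency and modulation schemes

For CDMA, call $\pi$ *symmetric* if it is invariant under exchanging the two bit values. Such a channel is described by the law, given $b=1$, of the field $h$ in $m(\tau)\propto e^{h\tau}$. For a chip of degree $l$, put

$$W(\tau)=\exp\Big\{\frac\beta2\omega^2-\frac\beta2\Big(\omega+\frac1{\sqrt C}\sum_{i=1}^l\xi_i(1-\tau_i)\Big)^2\Big\}.$$

The equation $\pi=V(T\pi)$ becomes

$$h\overset d=\sum_{i=1}^{c-1}u_i,\qquad u\overset d=\frac12\sum_{\tau_1=\pm1}\tau_1\log\sum_{\tau_2,\dots,\tau_l}W(\tau)\,e^{\sum_{i\ge2}h_i\tau_i}.\tag{14}$$

Here the $h_i,u_i$ are independent copies, and $c,l$ have laws $cP_C(c)/C$ and $lP_L(l)/L$. These are the RS equations of [1] at the Nishimori temperature, where the detector knows the noise variance. With $c\sim P_C$ and $l\sim P_L$, the entropy is

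$$s=\mathbb E\log\big(1+e^{-2\sum_{i\le c}u_i}\big)+\frac1\chi\,\mathbb E\log\sum_\tau W(\tau)\,e^{\sum_ih_i(\tau_i-1)}-C\,\mathbb E\log\big(1+e^{-2(h+u)}\big).\tag{15}$$

**Corollary.** *For every gain law $\phi$, the spectral efficiency converges to the minimum of $\chi(\log2-s)$ over the symmetric channels solving (14). The limit depends on $\phi$ only through the law of $|\xi|$.*

*Proof.* The system of Section 4.4 is invariant under $(b,y)\to(-b,-y)$, so every $\pi_j$ is symmetric. Symmetry survives the limits $K\to\infty$ and $\delta\downarrow0$. The upper bound therefore involves only symmetric fixed points, and one of these attains $s^*$.

For symmetric $\pi$, reversing the sign of $\xi_i$ amounts to reversing $b_i$ and its observation. This leaves $R_l$ unchanged. It also leaves $T_l\pi$ unchanged, since this channel is symmetric for each set of gains, by the global reversal. ∎

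In particular, the unmodulated code $\xi=1$ and the randomly signed code $\xi=\pm1$ have the same limit, even where solutions coexist. In [1] this equivalence was supported by a linear stability calculation, and a difference under strong correlations was left as a possibility.

### 5.2 Bit error rate

**Theorem 2.** *Let $\phi$ be symmetric, with no mass at zero. For all but countably many $\beta>0$ there is a maximiser $\pi$ such that the posterior of a uniformly chosen bit converges in law to $\rho(T\pi)$. The optimal BER then converges to*

$$\mathbb P\Big(\sum_{i\le c}u_i<0\Big)+\frac12\,\mathbb P\Big(\sum_{i\le c}u_i=0\Big),\qquad c\sim P_C .$$

The statement concerns the original system, with no bits revealed.

*Proof.* Add a direct channel $\sigma$, and write $s_K(\beta,\sigma)\to s^*(\beta,\sigma)$ for the entropy per user. Let $\rho_K(\beta,\sigma)$ be the channel from a uniformly chosen bit to all the data except its own direct output. It is increasing in both arguments. By the chain rule, the differential of $s_K$ in $\sigma$ is $\langle\rho_K,d\sigma\rangle$.

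*Step 1: revealing a few bits has little effect.* Put $\sigma_\epsilon=(1-\epsilon)\mathbf0+\epsilon\mathbf1$ and $e_K(\beta,\epsilon)=H(\rho_K(\beta,\sigma_\epsilon))$. Then $s_K(\beta,\sigma_\epsilon)$ is convex in $\epsilon$, with slope $-e_K$. Let $-e(\beta)$ be the right derivative of its limit at $\epsilon=0$.

By convexity, $\liminf_Ke_K(\beta,\epsilon)$ and $\limsup_Ke_K(\beta,\epsilon)$ both tend to $e(\beta)$ as $\epsilon\downarrow0$. Hence $e$ is non-increasing, and $\liminf_Ke_K(\beta,0)\ge e(\beta)$.

Let $\zeta_\mu$ and $\zeta'_\mu$ be the posterior means of the noiseless signal on chip $\mu$, without and with the revealed bits. The derivative of Gaussian mutual information in $\beta$ is half the minimum mean square error of the signal [24]. Revealing the bits lowers $s_K$ by at most $\epsilon\log2$, so

$$\int_0^\infty\frac1K\sum_\mu\mathbb E(\zeta'_\mu-\zeta_\mu)^2\,d\beta\le2\epsilon\log2 .\tag{16}$$

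Let $P_\mu,P'_\mu$ be the corresponding joint posteriors of the inputs of $\mu$, when its own signal and gains are withheld. Each term of (16) equals $\mathbb E\,\Gamma_{l_\mu}(P_\mu,P'_\mu,\beta)$. Here $\Gamma_l(P,P',\beta)$ is the mean square difference of the estimates made from priors $P$ and $P'$, when the inputs are drawn from $P'$. It is lower semicontinuous by Fatou's lemma.

Moreover, $\Gamma_l=0$ only if $P=P'$. The logarithmic derivative of the output density is $\beta(\zeta-y)$, so $\Gamma_l=0$ makes the two output densities equal for almost all gains. Then $\sum_i\xi_ib_i$ has the same law under $P$ and $P'$. Now

$$\mathbb E_P\,e^{\sum_i\xi_ib_i}=\prod_i\cosh\xi_i\ \sum_{J\subseteq\{1,\dots,l\}}\mathbb E_P\Big[\prod_{i\in J}b_i\Big]\prod_{i\in J}\tanh\xi_i .$$

Varying the signs of the gains isolates every moment, so $P=P'$.

By compactness, $\Gamma_l$ is bounded below when $\|P-P'\|$ is, for bounded $l$ and $\beta$ in a compact interval of $(0,\infty)$. Data processing gives

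$$e_K(\beta,0)-e_K(\beta,\epsilon)\le\frac1K\sum_\mu l_\mu\,\mathbb E\big[H(P_\mu)-H(P'_\mu)\big],$$

where the entropies on the right are those of the input distributions. Users without chips contribute nothing to the left side. Large degrees are negligible by the moment assumption. By (16), the integral of the right side over any such interval therefore tends to zero with $\epsilon$, uniformly in $K$.

Averaging over $[\beta-\eta,\beta]$ and using monotonicity gives $\limsup_Ke_K(\beta,0)\le e(\beta-\eta)$. Thus $e_K(\beta,0)\to e(\beta)$ at every continuity point of $e$, which excludes only countably many $\beta$. Fix such a point. Then

$$\gamma(\epsilon):=\limsup_K\,[e_K(\beta,0)-e_K(\beta,2\epsilon)]\to0\qquad\text{as }\epsilon\downarrow0 .$$

*Step 2: identification of the limit.* Let $z_1,z_2,\dots$ be test channels with a dense set of parameters $v$. For $\epsilon<1/2$ and a fixed index $i$, put

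$$\sigma=(1-\epsilon)\mathbf0+\epsilon\sum_{r\ge1}2^{-r}z_r,\qquad\sigma^\pm=\sigma\pm\epsilon2^{-i}(z_i-\mathbf0).$$

These channels lie between $\mathbf0$ and $\sigma_{2\epsilon}$. By (2), the slope of $s_K$ in the direction $z_i-\mathbf0$, anywhere between $\sigma^-$ and $\sigma^+$, is within $\gamma(\epsilon)+o(1)$ of $\langle\rho_K(\beta,\mathbf0),z_i-\mathbf0\rangle$.

Let $\pi^\epsilon$ be a maximiser for $\sigma$. Both $\sigma^\pm$ are comparable with $\sigma$, so Lemma 2 applies to $\pi^\epsilon$ under either channel. Since $s(\pi)$ is affine in $\sigma$,

$$s^*(\beta,\sigma^\pm)-s^*(\beta,\sigma)\ge\pm\epsilon2^{-i}\langle\rho(T\pi^\epsilon),z_i-\mathbf0\rangle .$$

Using both signs gives

$$\limsup_K\big|\langle\rho_K(\beta,\mathbf0)-\rho(T\pi^\epsilon),\,z_i-\mathbf0\rangle\big|\le\gamma(\epsilon).$$

Let $\pi$ be a limit point of $\pi^\epsilon$ as $\epsilon\downarrow0$. It is a maximiser for the direct channel $\mathbf0$, because $|s^*(\beta,\sigma)-s^*(\beta,\mathbf0)|\le\epsilon\log2$.

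Finally, $\langle a,\mathbf0-z_v\rangle$ differs from $\int h_2(m\cdot v)\,da$ by a constant independent of $a$. These integrals determine weak convergence, so $\rho_K(\beta,\mathbf0)\to\rho(T\pi)$. The BER is the mean of the continuous function $\min\{m(1),m(-1)\}$. ∎

### 5.3 Parity check codes

Take uniform bits, let each chip emit the parity of its inputs, and let $\sigma$ be a binary memoryless symmetric channel. All cosets of the resulting code are equivalent, so $H(b|D)$ is the entropy of a uniform codeword given the received word. Theorem 1 thus gives the RS formula of [16], as a maximum over density evolution fixed points, for every degree profile of Section 2.1. Odd and irregular check degrees are included.

## 6 Discussion

The equilibrium predictions of [1] for sparse CDMA at the Nishimori temperature hold at finite connectivity, including the regime of coexisting solutions. Every solution of (3) bounds the spectral efficiency from above, and the best bound is exact. The maximum must be taken over all solutions. It is not shown that the two solutions reached by population dynamics in [1] are the only candidates, nor that an efficient detector attains the optimal BER.

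Three cases lie outside the theorem. A mismatched detector does not use the true posterior, on which (2) depends. The composite codes of [1] have a dense part, which violates the assumption on degrees. In the stochastic block model the graph depends on the symbols. The last two retain the degradation order, so the comparison of Section 4.3 may extend to them, but this is not proved here.

## Bibliography

1. J. R. Raymond, *Typical case behaviour of spin systems in random graph and composite ensembles*, PhD thesis, Aston University; arXiv:0904.2506.
2. J. Raymond and D. Saad, Sparsely-spread CDMA – a statistical mechanics based analysis, arXiv:0704.0098.
3. T. Tanaka, A statistical-mechanics approach to large-system analysis of CDMA multiuser detectors, *IEEE Trans. Inf. Theory* 48 (2002).
4. A. Montanari and D. Tse, Analysis of belief propagation for non-linear problems: the example of CDMA, arXiv:cs/0602028.
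5. S. B. Korada and N. Macris, Tight bounds on the capacity of binary input random CDMA systems, arXiv:0803.1454.
6. G. Reeves and H. D. Pfister, The replica-symmetric prediction for compressed sensing with Gaussian matrices is exact, *Proc. ISIT* (2016).
7. J. Barbier, N. Macris, M. Dia and F. Krzakala, Mutual information and optimality of approximate message-passing in random linear estimation, arXiv:1701.05823.
8. M. Yoshida and T. Tanaka, Analysis of sparsely-spread CDMA via statistical mechanics, *Proc. ISIT* (2006).
9. A. Montanari, Estimating random variables from random sparse observations, arXiv:0709.0145.
10. A. Coja-Oghlan, F. Krzakala, W. Perkins and L. Zdeborová, Information-theoretic thresholds from the cavity method, *Adv. Math.* 333 (2018).
11. A. Coja-Oghlan, M. Hahn-Klimroth, P. Loick, N. Müller, K. Panagiotou and M. Pasch, Inference and mutual information on random factor graphs, arXiv:2007.07494.
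12. K. Panagiotou and M. Pasch, Mutual information, information-theoretic thresholds and the condensation phenomenon at positive temperature, arXiv:2207.11002.
13. T. Dominguez and J.-C. Mourrat, Mutual information for the sparse stochastic block model, arXiv:2209.04513.
14. T. Dominguez and J.-C. Mourrat, Critical point representation of the mutual information in the sparse stochastic block model, arXiv:2406.15233.
15. Q. Yu and Y. Polyanskiy, Ising model on locally tree-like graphs: uniqueness of solutions to cavity equations, *IEEE Trans. Inf. Theory* 70 (2024).
16. A. Montanari, Tight bounds for LDPC and LDGM codes under MAP decoding, *IEEE Trans. Inf. Theory* 51 (2005).
17. A. Giurgiu, N. Macris and R. Urbanke, Spatial coupling as a proof technique and three applications, arXiv:1301.5676.
18. S. Franz and M. Leone, Replica bounds for optimization problems and diluted spin systems, *J. Stat. Phys.* 111 (2003).
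19. J. Barbier, C. L. Chan and N. Macris, Adaptive path interpolation method for sparse systems, arXiv:1806.05121.
20. M. Aizenman, R. Sims and S. L. Starr, Extended variational principle for the Sherrington–Kirkpatrick spin-glass model, *Phys. Rev. B* 68 (2003).
21. J. Barbier and D. Panchenko, Strong replica symmetry in high-dimensional optimal Bayesian inference, *Commun. Math. Phys.* 393 (2022).
22. S. Kumar, A. J. Young, N. Macris and H. D. Pfister, Threshold saturation for spatially coupled LDPC and LDGM codes on BMS channels, *IEEE Trans. Inf. Theory* 60 (2014).
23. D. Blackwell, Equivalent comparisons of experiments, *Ann. Math. Statist.* 24 (1953).
24. D. Guo, S. Shamai and S. Verdú, Mutual information and minimum mean-square error in Gaussian channels, *IEEE Trans. Inf. Theory* 51 (2005).
25. P. Diaconis and M. Shahshahani, Generating a random permutation with random transpositions, *Z. Wahrsch. Verw. Gebiete* 57 (1981).
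26. S. Janson, The probability that a random multigraph is simple. II, *J. Appl. Probab.* 51A (2014).

## Appendix A: Self-averaging estimates

This appendix proves Lemma 4. Let $N$ be the number of sockets. It is of order $K$, and the empirical degree moments used below are bounded. In the interpolating ensemble, these statements fail with a probability that decays faster than any power of $K$.

### A.1 Changing the degree lists

Removing a factor raises the entropy by the conditional mutual information between its inputs and output, which lies in $[0,l\log q]$.

To add a user of degree $c$, take a uniform injection into the $N+c$ sockets. Move any ports that land on the new user to uniformly chosen unused old sockets. The result is a uniform injection into the old sockets. The affected factors have expected total degree at most $c\sum_\mu l_\mu^2/N=O(c)$, and an isolated user contributes at most $\log q$. This proves (i).

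Two lists can be compared by removing surplus factors, adding missing users, removing surplus users, and then adding missing factors. In this order the ports never outnumber the sockets.

### A.2 Fluctuations

*Symbols and noise.* Fix the graph, and represent each output as a function of its symbols and an independent noise variable. For user $k$, let $\mathcal N$ consist of $k$ and the users sharing a factor with it. Let $D^-$ omit its direct output and the outputs of its factors. The quantity $S^-=-\log P(b_{\setminus k}|D^-)$ depends on neither $b_k$ nor its direct noise. Conditional independence gives

$$S-S^-=-\log P(b_{\mathcal N}|D)+\log P(b_{\mathcal N\setminus k}|D^-).$$

For any data, $\mathbb P(-\log P(b_{\mathcal N}|\text{data})>\lambda)\le q^{|\mathcal N|}e^{-\lambda}$. Hence $\mathbb E(S-S^-)^2=O(|\mathcal N|^2)$. Omitting the output of one factor similarly gives $O(l^2)$ for its noise variable.

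The Efron–Stein inequality bounds the variance of $S$, given the graph, by the sum of these terms. The sum has mean $O(K)$. No positivity of the kernels is used.

*The injection.* Fix the degree lists, and represent the injection by a uniform permutation of the sockets. The random transposition walk has spectral gap $2/N$ [25]. Thus any function $\psi$ of the permutation satisfies

$$\operatorname{Var}\psi\le\frac N4\,\mathbb E(\psi-\psi')^2,$$

where $\psi'$ is its value after two independent uniform positions are exchanged.

Take $\psi$ to be the entropy given the graph. An exchange rewires at most two factors, of degrees $l,l'$, and changes $\psi$ by at most $(l+l')\log q$. Therefore $\operatorname{Var}\psi=O(\sum_\mu l_\mu^3)=O(K)$.

With bounded second moments on both sides, the probability of having no repeated edges is bounded away from zero [26]. This proves (iii).

*The lists.* In two independent samples of the interpolating ensemble, the numbers of users of degree $c$ differ by at most $\sqrt{2KP_C(c)}$ on average. Analogous bounds hold for chips and probes. The moment assumption gives $\sum_c(1+c)\sqrt{P_C(c)}<\infty$, and likewise for $P_L$. By (i), the mean entropy given the lists therefore fluctuates by $O(\sqrt K)$ in $L^1$.

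Adding the three contributions proves (ii). ∎
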